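\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbf A}
\newcommand{\GG}{\mathfrak G}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The sharpened Hausdorff-Young inequality]{A Short Proof of the Sharpened Hausdorff-Young Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Normalize the Fourier transform on $\R^d$ by
\[ \widehat f(\xi)=\int_{\R^d} e^{-2\pi i x\cdot\xi}f(x)\,dx, \]
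and fix exponents $1<p<2$ and $q=p/(p-1)$. Beckner \cite{beckner}, extending work of Babenko \cite{babenko}, proved that every $f\in L^p(\R^d)$ satisfies
\begin{equation}\label{eq:beckner}
\norm{\widehat f}_q\le \A_p^d\norm{f}_p,\qquad \A_p=p^{1/2p}q^{-1/2q}.
\end{equation}
Let $\GG$ be the set of Gaussians $\lambda e^{-x\cdot Mx+x\cdot v}$, with $\lambda\in\CC$, $v\in\CC^d$, and $M$ a real symmetric positive definite matrix. A computation shows that these give equality in \eqref{eq:beckner}, and Lieb \cite{lieb} showed that no other function does. Christ \cite[Theorem~1.1]{christ} strengthened \eqref{eq:beckner} by a term quadratic in
\[ \dist_p(f,\GG)=\inf_{g\in\GG}\norm{f-g}_p . \]

We give a short proof of Christ's theorem, in the following form.

\begin{theorem}\label{thm:main}
For each $p\in(1,2)$ there is a constant $c_p>0$ such that, for all $d\ge1$ and all $0\ne f\in L^p(\R^d)$,
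\begin{equation}\label{eq:main}
\norm{\widehat f}_q\le\Big[\A_p^d-c_p\A_p^d\Big(\frac{\dist_p(f,\GG)}{\norm{f}_p}\Big)^2\,\Big]\norm{f}_p .
\end{equation}
\end{theorem}

In \cite{christ}, an unspecified $c(p,d)>0$ stands in place of $c_p\A_p^d$. The dependence on $d$ in \eqref{eq:main} requires no additional work, and \S\ref{sec:sharp} shows that it cannot be improved. Beyond textbook material, the proof uses only Beckner's inequality \eqref{eq:beckner}. In particular, Lieb's characterization of extremizers is a consequence of the argument and is not needed for it. The finer local expansions of \cite[Theorems~1.2 and~1.3]{christ} are not treated here.

\subsection{Localization in place of compactness}

Define the deficit of $f$ and, for $f\neq0$, its relative distance to $\GG$ by
\[
\D(f)=\norm{f}_p^p-\A_p^{-dp}\norm{\widehat f}_q^p,
\qquad
\rho(f)=\frac{\dist_p(f,\GG)}{\norm{f}_p}.
\]
The difficulty in Theorem~\ref{thm:main} is to bound $\D(f)$ from below when $f$ is far from $\GG$. Christ's proof, the only earlier one known to us, does so by establishing that extremizing sequences are precompact modulo symmetries. That step occupies most of \cite{christ}. It involves the theorems of Balog-Szemer\'edi and Fre{\u\i}man, approximation of multiprogressions by lattices, and a lifting to $\mathbb Z^d\times\R^d$. We replace all of it by the following statement, whose proof takes about a page and a half.

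\begin{proposition}\label{prop:global}
Let $\eps,\delta>0$. If the inequality $\D(f)\ge\delta\norm{f}_p^p$ holds for all nonzero $f\in L^p(\R^d)$ with $\rho(f)=\eps$, then it also holds for all those with $\rho(f)>\eps$.
\end{proposition}

What remains is a perturbative estimate.

\begin{proposition}\label{prop:local}
There are $\eps\in(0,\frac12)$ and $\kappa>0$, depending only on $p$, such that $\D(f)\ge\kappa\rho(f)^2\norm{f}_p^p$ for all nonzero $f\in L^p(\R^d)$ with $\rho(f)\le\eps$.
\end{proposition}

\subsection{Earlier work}

The division of a stability proof into a local and a global part goes back to Bianchi and Egnell \cite{BE}. For the global part, one can try to deform $f$ without increasing its deficit, and to stop on reaching the region in which the local estimate applies. This idea was used by Christ \cite{christRS} for the Riesz-Sobolev inequality, by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for the Sobolev inequality, and by Ammari and Figalli \cite{AF} for Brascamp-Lieb inequalities. Their deformations are deterministic and come from symmetrization or from heat flow. For the Hausdorff-Young inequality, Bennett, Bez and Carbery \cite{BBC} showed that the natural heat flow monotonicity fails unless $q$ is an even integer.

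A monotonicity does hold on average. It is due to Janson \cite{janson}, and Ivanisvili and Volberg \cite{IV} connected it with Beckner's proof. Qiu and Xiong \cite{QX} express it in terms of Gaussian windows and use it to obtain sharp constants in noncommutative settings. Lemma~\ref{lem:window} below is an instance of this known monotonicity; we derive it from \eqref{eq:beckner} by a product argument of the kind used in \cite{beckner} and \cite{lieb}. Our contribution is the observation that the stopping argument still works when the average is realized by a continuous random path. Up to normalization and a change of probability measure, this path is Eldan's stochastic localization \cite{eldan} of $|f|^p$. Related processes have been applied to other stability problems, for instance in \cite{EM}.

Our proof of Proposition~\ref{prop:local} is a condensed version of Christ's analysis of the second variation. Both the splitting of a perturbation according to its pointwise size and the use of the Hermite spectrum are taken from \cite{christ}. We select the comparison Gaussian by maximizing a pairing, much as Figalli and Zhang \cite{FZ} do for the Sobolev inequality.

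\section{Outline of the proof}

\begin{enumerate}
\item Multiply $f$ by all translates of a Gaussian window. The total deficit of the resulting pieces is at most $\D(f)$. If the window is narrow, the pieces are on average close to Gaussians (\S\ref{sec:window}).
\item Brownian motion organizes these pieces into a continuous random path starting at $f$, along which the deficit is a supermartingale. Stopping the path when $\rho$ falls to $\eps$ proves Proposition~\ref{prop:global} (\S\ref{sec:stop}).
\item For small perturbations of a Gaussian that are normal to $\GG$, Taylor expansion and the Hermite spectrum give a quadratic lower bound for the deficit (\S\ref{sec:second}).
\item Up to symmetries, every function near $\GG$ is such a perturbation (\S\ref{sec:choice}). Proposition~\ref{prop:local} and Theorem~\ref{thm:main} follow (\S\ref{sec:end}).
\end{enumerate}

\section{Notations}

Functions are complex-valued, and $C_c$ is the space of continuous, compactly supported functions on $\R^d$. The letter $C$ stands for finite positive constants that depend on $p$ alone. We write $\gamma$ for the probability measure $(2\pi)^{-d/2}e^{-|y|^2/2}\,dy$ and $\norm{\cdot}_{r,\gamma}$ for the norm of $L^r(\gamma)$. The Gaussian $G(x)=e^{-\pi|x|^2}$ satisfies $\widehat G=G$ and $\norm{G}_q=\A_p^d\norm{G}_p$.

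By \eqref{eq:beckner}, $\D$ is continuous on $L^p$ and $0\le\D(f)\le\norm{f}_p^p$. The function $\rho$ is continuous on $L^p\setminus\{0\}$, and $\rho\le1$ because $0\in\GG$.

A \emph{symmetry} is a map $f\mapsto\lambda e^{i\xi\cdot x}f(Lx+a)$, with $0\ne\lambda\in\CC$, $a,\xi\in\R^d$, and $L$ an invertible real matrix. Symmetries act transitively on $\GG\setminus\{0\}$, and they preserve both $\rho(f)$ and $\D(f)/\norm{f}_p^p$.

\section{Gaussian localization}\label{sec:window}

For $t>0$ let
\[ g_t(x)=(t/2\pi)^{d/2p}\,e^{-t|x|^2/2p}. \]
Then $g_t^p$ is the centered normal density with covariance $t^{-1}I$. In particular $\norm{g_t}_p=1$ and $\norm{\widehat{g_t}}_q=\A_p^d$. For $f\in C_c$ and $a\in\R^d$ set
\[ f_{t,a}(x)=f(x)\,g_t(x-a). \]
By Fubini's theorem,
\begin{equation}\label{eq:mass}
\int\norm{f_{t,a}}_p^p\,da=\norm{f}_p^p .
\end{equation}

\begin{lemma}[Localization does not increase the deficit]\label{lem:window}
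For $f\in C_c$ and $t>0$,
\[ \int\D(f_{t,a})\,da\le\D(f). \]
\end{lemma}

\begin{proof}
Let $V(a,\xi)=\widehat{f_{t,a}}(\xi)$. For fixed $\xi$, the function $a\mapsto V(a,\xi)$ is the convolution of $e^{-2\pi ix\cdot\xi}f(x)$ with the even function $g_t$, so its Fourier transform is $\eta\mapsto\widehat f(\xi+\eta)\widehat{g_t}(\eta)$. Apply \eqref{eq:beckner} in the variable $a$, and then Minkowski's integral inequality with exponent $q/p>1$:
\begin{align*}
\A_p^{dq}\norm{\widehat f}_q^q
&=\iint|\widehat f(\xi+\eta)\widehat{g_t}(\eta)|^q\,d\eta\,d\xi\\
&\le\A_p^{dq}\int\Big(\int|V(a,\xi)|^p\,da\Big)^{q/p}d\xi\\
&\le\A_p^{dq}\Big(\int\Big(\int|V(a,\xi)|^q\,d\xi\Big)^{p/q}da\Big)^{q/p}.
\end{align*}
Thus $\norm{\widehat f}_q^p\le\int\norm{\widehat{f_{t,a}}}_q^p\,da$. Together with \eqref{eq:mass}, this proves the lemma.
\end{proof}

\begin{lemma}[Narrow pieces are nearly Gaussian]\label{lem:narrow}
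For $f\in C_c$,
\[ \lim_{t\to\infty}\int\dist_p(f_{t,a},\GG)^p\,da=0. \]
\end{lemma}

\begin{proof}
Since $f(a)g_t(\cdot-a)\in\GG$, the integral is at most
\[
\iint|f(x)-f(a)|^pg_t(x-a)^p\,dx\,da
=\int\norm{f(\cdot+t^{-1/2}y)-f}_p^p\,d\gamma(y).
\]
This tends to $0$ by the continuity of translation in $L^p$ and dominated convergence.
\end{proof}

\section{Proof of Proposition~\ref{prop:global}}\label{sec:stop}

We use the optional stopping theorem \cite[\S1.3]{KS} in the following form: if $(X_t)_{t\ge0}$ is a supermartingale with continuous paths and $\tau$ is a stopping time, then $\E X_{\min(\tau,t)}\le\E X_0$ for every finite $t$.

Let $\rho(f)>\eps$. We must show that $\D(f)\ge\delta\norm{f}_p^p$. Since the set $\{\rho>\eps\}$ is open in $L^p$ and $\D$ is continuous, we may assume that $f\in C_c$. Let $(B_t)$ be a standard Brownian motion in $\R^d$ with $B_0=0$, equipped with its natural filtration, and define random functions
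\[ F_t(x)=f(x)\exp\Big(\frac{x\cdot B_t-t|x|^2/2}{p}\Big). \]
Then $F_0=f$ and $F_t\in C_c$. Because $f$ has compact support, $t\mapsto F_t$ is a continuous path in $L^p\setminus\{0\}$.

For $t>0$ the random vector $a=B_t/t$ has density $g_t^p$, and $F_t=f_{t,a}/g_t(a)$. Consequently
\begin{equation}\label{eq:average}
\E\,\Phi(F_t)=\int\Phi(f_{t,a})\,da
\end{equation}
for every continuous $\Phi:L^p\to[0,\infty)$ that is positively homogeneous of degree $p$. This applies to $\norm{\cdot}_p^p$, to $\D$, and to $\dist_p(\cdot,\GG)^p$.

Consider the continuous process
\[ X_t=\D(F_t)-\delta\norm{F_t}_p^p . \]
By \eqref{eq:average}, \eqref{eq:mass} and Lemma~\ref{lem:window}, $X_t$ is integrable and $\E X_t\le X_0$, whatever the initial function in $C_c$. Moreover, $F_{s+t}$ is obtained from $F_s$ by the formula that produces $F_t$ from $f$, with $B_t$ replaced by $B_{s+t}-B_s$. This increment has the law of $B_t$ and is independent of the past up to time $s$. So the conditional expectation of $X_{s+t}$, given that past, is at most $X_s$. That is, $(X_t)$ is a supermartingale.

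Define the stopping time
\[ \tau=\inf\{t\ge0:\rho(F_t)\le\eps\}\in(0,\infty]. \]
If $\tau\le t$, then $\rho(F_\tau)=\eps$ by continuity, and so $X_\tau\ge0$ by hypothesis. If $\tau>t$, then $\rho(F_t)>\eps$, and so
\[ X_t\ge-\delta\norm{F_t}_p^p\ge-\delta\eps^{-p}\dist_p(F_t,\GG)^p. \]
In either case $X_{\min(\tau,t)}\ge-\delta\eps^{-p}\dist_p(F_t,\GG)^p$. Optional stopping and \eqref{eq:average} now give
\[
\D(f)-\delta\norm{f}_p^p=X_0\ge\E X_{\min(\tau,t)}
\ge-\delta\eps^{-p}\int\dist_p(f_{t,a},\GG)^p\,da .
\]
By Lemma~\ref{lem:narrow}, the right-hand side tends to $0$ as $t\to\infty$. \qed

\section{Second variation about a Gaussian}\label{sec:second}

Following Beckner \cite{beckner}, we transfer the Fourier transform to Gauss space. For $r\in\{p,q\}$ define
\[ J_rw(x)=w(\sqrt{2\pi r}\,x)\,G(x). \]
This is a bijection from $L^r(\gamma)$ onto $L^r(\R^d)$, with $\norm{J_rw}_r=\norm{G}_r\norm{w}_{r,\gamma}$. Define $T:L^p(\gamma)\to L^q(\gamma)$ by $\widehat{J_pw}=J_q(Tw)$. Then $T1=1$ and
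\begin{equation}\label{eq:transfer}
\D(J_pw)=\norm{G}_p^p\big(\norm{w}_{p,\gamma}^p-\norm{Tw}_{q,\gamma}^p\big).
\end{equation}
In particular, $\norm{Tw}_{2,\gamma}\le\norm{Tw}_{q,\gamma}\le\norm{w}_{p,\gamma}$.

For $z\in\CC^d$ let $e_z(y)=e^{z\cdot y-z\cdot z/2}$, the dot product being bilinear. The Hermite polynomials $H_\alpha=(\alpha!)^{-1/2}\partial_z^\alpha e_z|_{z=0}$ are real, have degree $|\alpha|$, and form an orthonormal basis of $L^2(\gamma)$. For $w\in L^p(\gamma)$ write $w_\alpha=\int wH_\alpha\,d\gamma$.

\begin{lemma}[Spectrum of $T$]\label{lem:spectrum}
Every $w\in L^p(\gamma)$ satisfies $\int Tw\,d\gamma=w_0$ and
\[ \norm{Tw}_{2,\gamma}^2=\sum_\alpha(p-1)^{|\alpha|}|w_\alpha|^2 . \]
\end{lemma}

\begin{proof}
Put $\omega=-i\sqrt{p-1}$. The formula $\int e^{-\pi|x|^2+b\cdot x}\,dx=e^{b\cdot b/4\pi}$, for $b\in\CC^d$, gives
\[
\widehat{J_pe_z}(\xi)
=\exp\big(\tfrac{p-1}2\,z\cdot z-i\sqrt{2\pi p}\,z\cdot\xi\big)G(\xi)
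=J_qe_{\omega z}(\xi).
\]
Differentiation under the integral sign at $z=0$ shows that $TH_\alpha=\omega^{|\alpha|}H_\alpha$. Hence $(Tw)_\alpha=\omega^{|\alpha|}w_\alpha$ for polynomials $w$, and by density for all $w\in L^p(\gamma)$. The case $\alpha=0$ is the first claim, and Parseval's identity gives the second.
\end{proof}

Call $u\in L^p(\gamma)$ \emph{normal} if
\begin{equation}\label{eq:normal}
\Re u_\alpha=0\ \text{ for }|\alpha|\le2
\qquad\text{and}\qquad
\Im u_\alpha=0\ \text{ for }|\alpha|\le1 .
\end{equation}

\begin{lemma}[Normal perturbations]\label{lem:second}
There is $\sigma_0\in(0,1]$, depending only on $p$, for which the following holds. If $u$ is normal and $\sigma=\norm{1+u}_{p,\gamma}^p-1$ is at most $\sigma_0$, then
\[
\norm{u}_{p,\gamma}^2\le C\sigma
\qquad\text{and}\qquad
\norm{1+u}_{p,\gamma}^p-\norm{1+Tu}_{q,\gamma}^p\ge\tfrac{2-p}4\,\sigma .
\]
\end{lemma}

\begin{proof}
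\emph{The size of $u$.}
For $z\in\CC$ put
\[ \Psi(z)=|1+z|^p-1-p\Re z,\qquad Q(z)=(p-1)(\Re z)^2+(\Im z)^2 . \]
Near $0$ we have $\Psi(z)=\frac p2Q(z)+O(|z|^3)$, and $\frac p2>p-1$. Also $\Psi(z)>0$ for $z\ne0$ by strict convexity, and $\Psi(z)/|z|^p\to1$ as $|z|\to\infty$. So there is $\eta>0$, depending only on $p$, such that
\[
(p-1)Q(z)\le\Psi(z)\ \text{ if }|z|\le\eta,
\qquad
|z|^p\le C\Psi(z)\ \text{ if }|z|>\eta .
\]
Split $u=u^\sharp+u^\flat$, where $u^\sharp=u\mathbf 1_{\{|u|\le\eta\}}$. Since $u_0=0$, we have $\sigma=\int\Psi(u)\,d\gamma\ge0$. Therefore
\begin{equation}\label{eq:split}
(p-1)\int Q(u^\sharp)\,d\gamma\le\sigma,
\qquad
\norm{u^\flat}_{p,\gamma}\le C\sigma^{1/p}.
\end{equation}
As $\sigma\le1$, it follows that $\norm{u}_{p,\gamma}\le\norm{u^\sharp}_{2,\gamma}+\norm{u^\flat}_{p,\gamma}\le C\sigma^{1/2}$. This is the first conclusion.

\smallskip
\emph{The size of $Tu$.}
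Define a seminorm $N$ on the real vector space $L^p(\gamma)$ by
\[
N(w)^2=\sum_{|\alpha|\ge3}(p-1)^{|\alpha|}(\Re w_\alpha)^2
+\sum_{|\alpha|\ge2}(p-1)^{|\alpha|}(\Im w_\alpha)^2 .
\]
By Lemma~\ref{lem:spectrum}, $N(w)\le\norm{Tw}_{2,\gamma}\le\norm{w}_{p,\gamma}$ for all $w$, and $N(u)=\norm{Tu}_{2,\gamma}$ because $u$ is normal. Since $p-1<1$, Bessel's inequality for the bounded functions $\Re u^\sharp$ and $\Im u^\sharp$, followed by \eqref{eq:split}, gives
\[ N(u^\sharp)^2\le(p-1)^2\int Q(u^\sharp)\,d\gamma\le(p-1)\sigma . \]
Hence $\norm{Tu}_{2,\gamma}\le N(u^\sharp)+N(u^\flat)\le\sqrt{(p-1)\sigma}+C\sigma^{1/p}$. Because $(p-1)(q-1)=1$ and $\sigma\le 1$,
\begin{equation}\label{eq:Tu}
(q-1)\norm{Tu}_{2,\gamma}^2\le\sigma+C\sigma^{\frac12+\frac1p}.
\end{equation}

\smallskip
\emph{Expansion in $L^q$.}
Let $r=\min(3,q)>2$. For all $z\in\CC$,
\[ |1+z|^q\le1+q\Re z+\tfrac q2(q-1)|z|^2+C|z|^r+C|z|^q . \]
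For $|z|\le\frac12$ this follows from Taylor's formula, whose quadratic term is $\frac q2\big((q-1)(\Re z)^2+(\Im z)^2\big)$. For $|z|>\frac12$ it holds because $|1+z|^q$ and $|z|$ are $O(|z|^q)$. Substitute $z=Tu$ and integrate, using \eqref{eq:Tu}, the identity $\int Tu\,d\gamma=0$, and the bound $\norm{Tu}_{r,\gamma}\le\norm{Tu}_{q,\gamma}\le\norm{u}_{p,\gamma}\le C\sigma^{1/2}$. The result is
\[
\norm{1+Tu}_{q,\gamma}^q\le1+\tfrac q2\sigma+C\sigma^{\beta},
\qquad\text{where }\beta=\min\big(\tfrac12+\tfrac1p,\tfrac r2\big)>1 .
\]
Since $(1+s)^{p/q}\le1+\frac pqs$ for $s\ge0$, we obtain $\norm{1+Tu}_{q,\gamma}^p\le1+\frac p2\sigma+C\sigma^\beta$. Subtract this from $\norm{1+u}_{p,\gamma}^p=1+\sigma$, and choose $\sigma_0$ so that $C\sigma_0^{\beta-1}\le\frac{2-p}4$.
\end{proof}

\section{Choice of a Gaussian}\label{sec:choice}

\begin{lemma}[Reduction to normal perturbations]\label{lem:choice}
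If $f\ne0$ and $\rho(f)<\frac12$, then some symmetry maps $f$ to $J_p(1+u)$, where $u$ is normal and $\norm{1+u}_{p,\gamma}\le(1-2\rho(f))^{-1}$.
\end{lemma}

\begin{proof}
Set
\[
R(f,\varphi)=\frac{\Re\int f\overline\varphi}{\norm{f}_p\norm{\varphi}_q},
\qquad
m=\sup_{0\ne\varphi\in\GG}R(f,\varphi),
\]
and assume for now that $\norm{f}_p=1$. If $0\neq g\in\GG$, then $\varphi=g|g|^{p-2}$ is a Gaussian with $\int g\overline\varphi=\norm{g}_p\norm{\varphi}_q$. By H\"older's inequality,
\[ R(f,\varphi)\ge\norm{g}_p-\norm{f-g}_p\ge1-2\norm{f-g}_p. \]
Thus $m\ge1-2\rho(f)>0$.

\smallskip
\emph{The supremum is attained.}
Take a maximizing sequence
\[ \varphi_n(x)=\lambda_ne^{i\xi_n\cdot x}e^{-(x-a_n)\cdot M_n(x-a_n)},\qquad\norm{\varphi_n}_q=1, \]
and a smooth $\psi\in C_c$ with $\norm{f-\psi}_p<m/2$. Then $|\int\psi\overline{\varphi_n}|\ge m/2$ for large $n$. If $\mu_{n,1},\dots,\mu_{n,d}$ are the eigenvalues of $M_n$, then $|\lambda_n|$ is a fixed multiple of $\prod_j\mu_{n,j}^{1/2q}$. Enclose the support of $\psi$ in a cube of fixed size with edges parallel to the eigenvectors of $M_n$. Integration over this cube gives, with $K$ independent of $n$,
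\[
\frac m2\le K\prod_j\mu_{n,j}^{1/2q}\min\big(1,\mu_{n,j}^{-1/2}\big)
=K\prod_j\min\big(\mu_{n,j}^{1/2q},\,\mu_{n,j}^{-1/2p}\big).
\]
No factor in the last product exceeds $1$, so all $\mu_{n,j}$ remain in a compact subset of $(0,\infty)$, and so does $|\lambda_n|$. The sequence $(a_n)$ is bounded, for otherwise a subsequence of $(\varphi_n)$ would tend to $0$ uniformly on the support of $\psi$. Then $(\xi_n)$ is bounded, since integration by parts gives $\int\psi\overline{\varphi_n}=O(|\xi_n|^{-1})$. Along a subsequence all parameters converge, and $\varphi_n$ converges in $L^q$ to a maximizer.

\smallskip
\emph{The first variation.}
The value of $R$ is unchanged when one symmetry is applied to both arguments, so we may assume that the maximizer is $G^{p-1}$. Write $f=J_p(1+u)$. Let $P$ be either $H_\alpha$ with $|\alpha|\le2$, or $iH_\alpha$ with $|\alpha|\le1$. For small real $s$, the function $\varphi_s(x)=e^{sP(\sqrt{2\pi p}\,x)}G(x)^{p-1}$ belongs to $\GG$, and since $(p-1)q=p$,
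\[
R(f,\varphi_s)=\frac1{\norm{1+u}_{p,\gamma}}\cdot
\frac{\Re\int(1+u)e^{s\overline P}\,d\gamma}{\norm{e^{sP}}_{q,\gamma}} .
\]
This has its maximum $m>0$ at $s=0$. After multiplying $f$ by a positive constant we may therefore assume that $\Re\int(1+u)\,d\gamma=1$. Then $\norm{1+u}_{p,\gamma}=1/m$, which gives the asserted bound. Because $|P|e^{s|P|}\in L^q(\gamma)$ for small $s>0$, we may differentiate under the integral signs at $s=0$, obtaining
\[ 0=\Re\int(1+u)\overline P\,d\gamma-\int\Re P\,d\gamma=\Re\int u\overline P\,d\gamma . \]
As $P$ varies, these are the conditions \eqref{eq:normal}.
\end{proof}

\section{Conclusion of the proof of the main theorem}\label{sec:end}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Define $\eps\in(0,\frac12)$ by $(1-2\eps)^{-p}=1+\sigma_0$, and let $\rho(f)\le\eps$. By Lemma~\ref{lem:choice} we may assume that $f=J_p(1+u)$, where $u$ is normal and $\sigma=\norm{1+u}_{p,\gamma}^p-1\le\sigma_0\le1$. Lemma~\ref{lem:second} and \eqref{eq:transfer} show that $\sigma\ge0$ and that
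\[
\frac{\D(f)}{\norm{f}_p^p}\ge\frac{2-p}4\cdot\frac{\sigma}{1+\sigma}\ge\frac{2-p}8\,\sigma .
\]
On the other hand,
\[
\rho(f)^2\le\frac{\norm{f-G}_p^2}{\norm{f}_p^2}
=\frac{\norm{u}_{p,\gamma}^2}{(1+\sigma)^{2/p}}\le C\sigma .
\]
The proposition follows, with $\kappa=(2-p)/(8C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps,\kappa$ be as in Proposition~\ref{prop:local}. Then Proposition~\ref{prop:global} applies with $\delta=\kappa\eps^2$. Together the two propositions give
\[
\frac{\D(f)}{\norm{f}_p^p}\ge\kappa\min(\rho(f),\eps)^2\ge\kappa\eps^2\rho(f)^2
\]
for every $f\ne0$, since $\rho(f)\le1$ and $\eps\le1$. Therefore
\[
\frac{\norm{\widehat f}_q}{\A_p^d\norm{f}_p}
=\Big(1-\frac{\D(f)}{\norm{f}_p^p}\Big)^{1/p}
\le1-\frac{\kappa\eps^2}p\,\rho(f)^2 .
\]
This is \eqref{eq:main} with $c_p=\kappa\eps^2/p$, which depends only on $p$.
\end{proof}

\section{Sharpness of the dependence on the dimension}\label{sec:sharp}

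Suppose that \eqref{eq:main} holds on $\R^d$ with some $c>0$ in place of $c_p\A_p^d$. We claim that $c\le4\A_p^d$. For $g\in\GG$, inequality \eqref{eq:beckner} gives $\norm{g}_p=\A_p^{-d}\norm{\widehat g}_q\le\A_p^{-d}\norm{\widehat f}_q+\norm{f-g}_p$. Hence
\[ \norm{f}_p\le\A_p^{-d}\norm{\widehat f}_q+2\dist_p(f,\GG). \]
The functions $h_s(x)=e^{-\pi(1+is)|x|^2}$ satisfy
\[ \frac{\norm{\widehat{h_s}}_q}{\A_p^{d}\norm{h_s}_p}=(1+s^2)^{\frac d{2q}-\frac d4}\longrightarrow0\qquad\text{as }s\to\infty, \]
so $\liminf_{s\to\infty}\rho(h_s)\ge\frac12$. The claim follows because $\A_p^d-c\rho(h_s)^2$ must be nonnegative.

\end{document}
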